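\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title{The Spin-Boson model at strong coupling\\
\Large Convergence of the S-matrix and asymptotic completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a two-level system coupled to a massless Bose field, without a weak coupling assumption. Expanding the S-matrix in vertex operators, we remove the ultraviolet cutoff of the Ohmic model for Kondo parameter $\alpha<1/2$. We prove that scattering is asymptotically complete, and that every state relaxes to a unique ground state, both in this model and for every localized coupling with $\alpha<1$ whose form factor has no zeros at positive frequency. This includes infrared regular couplings of arbitrary strength.
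\end{abstract}

\section{Introduction}

The spin-boson model describes a two-level system coupled linearly to a massless Bose field. It is the simplest model of an atom that emits and scatters radiation. In its Ohmic version it is also the basic model of dissipative quantum mechanics \cite{Leg}. One expects that, whatever the initial state, the atom ends up in its ground state while finitely many bosons travel to infinity. This property is called asymptotic completeness, and the problem of proving it non-perturbatively was discussed by H\"ubner and Spohn \cite{HS}.

Completeness is known for massive bosons or with an infrared cutoff \cite{DG,FGS}, and for harmonic or almost harmonic atoms \cite{Arai,Sp97}. For massless bosons the obstacle is that a finite amount of energy could be emitted as infinitely many soft quanta \cite{HS,Ger}. De Roeck and Kupiainen \cite{DK} bounded the number of emitted bosons for weak, infrared regular coupling. On this basis completeness was proved by Faupin and Sigal \cite{FS} and by De Roeck, Griesemer and Kupiainen \cite{DGK}. To our knowledge the problem has remained open at strong coupling, and in the Ohmic case at any coupling. In the present work we settle both cases for couplings that are localized in space and do not vanish at any positive frequency. The tunnelling amplitude is arbitrary, and the only bound on the coupling is $\alpha<1$ for the Kondo parameter, which is zero in the infrared regular case. For $\alpha<1/2$ we also treat the Ohmic model without ultraviolet cutoff. The precise statement is Theorem~\ref{thm:main}.

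To remove the cutoff we use the idea by which Bahns and Rejzner \cite{BR} summed the real-time perturbation series of the Sine-Gordon model. In a time-ordered product of vertex operators the commutator function contributes only phases. What remains is a Coulomb gas, which can be estimated by a Cauchy determinant as in \cite{Fr}. We apply this to the expansion of the S-matrix in spin flips \cite{Leg}. That expansion, together with locality, also shows that the state of the atom and of the part of the field that has not yet passed it is eventually dominated by one fixed normal functional. This domination replaces the bound on the number of bosons.

Several other ingredients have precedents. Vector norms of S-matrix terms were estimated by neutral gases in \cite{BFR}. Our domination is an inequality of Pimsner--Popa type \cite{PP}, and half-line algebras were used in the scattering theory of quantum Markov chains in \cite{KM}. Combining the finiteness of the radiated energy with a nowhere vanishing form factor is the method of \cite{KSK} for classical radiation damping. The Ohmic ground state has been studied through a long range Ising model in \cite{Sp89,HHS1,HHS2,BHKP}. We need such an estimate uniformly in the cutoff, and prove it by a percolation argument in the spirit of \cite{AN}.

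In the second section we recall the properties of the free field that we need. The third section introduces the model and its expansion in vertex operators, and the fourth contains the estimates on the S-matrix. Interacting fields and the ground state are treated in the fifth and sixth section. Completeness is proved in the seventh. Two estimates on the Ising model are deferred to the appendix.

\section{The algebraic framework}

Let $\cF$ be the bosonic Fock space over $\mathfrak h=L^2(\R_+,dk)$, with vacuum $\Omega_0$, vacuum state $\omega_0$, number operator $N$ and Hamiltonian $\Hf=\int k\,a^*(k)a(k)dk$. For a Schwartz function $f$ put $\hat f(k)=\int f(x)e^{ikx}dx$ and
\[
J(f)=\int_0^\infty\sqrt k\,\big(\hat f(k)a^*(k)+\hat f(-k)a(k)\big)dk\,.
\]
For real $f$ let $W(f)=e^{iJ(f)}$ and $u_f=\sqrt k\hat f\in\mathfrak h$. Then $[J(f),J(h)]=2\pi i\int fh'$ and
\begin{gather}
W(f)W(h)=e^{-i\pi\int fh'}\,W(f+h)\,,\label{eq:weyl}\\
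\omega_0(W(f))=e^{-\|u_f\|^2/2}=\exp\Big(\tfrac12\iint f'(x)f'(y)\ln|x-y|\,dx\,dy\Big)\,,\label{eq:vev}\\
W(f)^*\Hf W(f)=\Hf-J(f')+\pi{\textstyle\int} f'^2\,.\label{eq:shift}
\end{gather}

\begin{rem}[\bf Notation]
We write $f_t=f(\cdot-t)$ and $\tau_t(A)=e^{it\Hf}Ae^{-it\Hf}$, so that $\tau_t(J(f))=J(f_t)$. Scalar products are antilinear in the first entry. Constants $C,c>0$ may change from line to line.
\end{rem}

\begin{defi}
For an interval $I\subset\R$, let $\cA(I)$ be the von Neumann algebra generated by the $W(f)$ with real $f\in C_c^\infty(I)$. On $\cH=\C^2\otimes\cF$ we identify $\cA(I)$ with $1\otimes\cA(I)$, and we set
\[
M=M_2(\C)\otimes\cA(0,\infty)\,.
\]
\end{defi}

By \eqref{eq:weyl}, algebras of disjoint intervals commute, and conjugation by any $W(f)$ preserves each $\cA(I)$. We also use the following standard facts about the chiral current, see e.g.\ \cite{BS}. The algebra $\cA(\R)$ is irreducible on $\cF$. The vector $\Omega_0$ is cyclic for $\cA(-\infty,0)$. Duality holds for half-lines, so that on $\cH$
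\begin{equation}\label{eq:dual}
\cA(-\infty,0)'=M\,.
\end{equation}
Finally,
\begin{equation}\label{eq:mix}
\tau_t(y)\to\omega_0(y)1\quad\text{weakly as }t\to+\infty,\qquad y\in\cA(a,\infty)\,,
\end{equation}
and likewise for left half-lines as $t\to-\infty$. Indeed, for $B_1,B_2$ localized in bounded intervals and large $t$ we have $\langle B_1\Omega_0,\tau_t(y)B_2\Omega_0\rangle=\langle B_2^*B_1\Omega_0,e^{it\Hf}y\Omega_0\rangle$, and $\Hf$ is absolutely continuous on $\Omega_0^\perp$.

\section{The Spin-Boson model and vertex operators}

\begin{defi}
For real $\rho\in C_c^\infty(\R)$ and $\kappa>0$, the \emph{smeared model} is
\[
H[\rho,\kappa]=H^0_\rho-\kappa\sigma_x\,,\qquad H^0_\rho=\Hf+\tfrac12\sigma_zJ(\rho)+\tfrac\pi4{\textstyle\int}\rho^2\,.
\]
Its Kondo parameter is $\alpha=\frac12\hat\rho(0)^2$. The coupling is called Ohmic if $\alpha>0$ and infrared regular if $\alpha=0$.
\end{defi}

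This operator is self-adjoint on the domain of $\Hf$, and the constant is chosen so that $\inf\spec H^0_\rho=0$. The spectral density $k|\hat\rho(k)|^2$ is $2\alpha k+o(k)$ at low frequency.

\begin{rem}
Up to a decoupled free field, this is the model of an atom in $\R^3$ coupled to a massless scalar field through a smooth, radial, compactly supported density. The function $\rho$ is proportional to the integral of that density over planes. For dipole coupling $\rho$ is replaced by $\rho'$, so $\alpha=0$. We will assume $\hat\rho(k)\neq0$ for $k>0$. An example is $\hat\rho(k)=|\hat\chi(k)|^2+|\hat\chi(\theta k)|^2$ for a bump function $\chi$ and all but countably many $\theta>0$.
\end{rem}

For real $w\in C_c^\infty(\R)$ let $D_w=\exp(\frac i2\sigma_zJ(w))$. By \eqref{eq:weyl} and \eqref{eq:shift},
\begin{equation}\label{eq:dress}
D_w^*H[\rho,\kappa]D_w=H^0_\zeta-\kappa\big(\sigma_+W(-w)+\sigma_-W(w)\big)\,,\qquad\zeta=\rho-w'\,.
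\end{equation}
We call this the model in the \emph{frame} $\zeta$. The tunnelling term is now a sum of two vertex operators. The smeared model itself is the case $\zeta=\rho$, $w=0$.

To remove the cutoff, fix $0<\alpha<\frac12$ and an even $\rho\geq0$ in $C_c^\infty(\R)$ with $\int\rho=\sqrt{2\alpha}$. Fix also a real $\zeta\in C_c^\infty(\R)$ with the same integral. Put $\rho^{(n)}(x)=n\rho(nx)$ and $\kappa_n=\kappa n^\alpha$, let $w^{(n)}$ be the compactly supported primitive of $\rho^{(n)}-\zeta$, and define
\[
H_n=D_{w^{(n)}}^*\,H[\rho^{(n)},\kappa_n]\,D_{w^{(n)}}\,.
\]
Two choices of $\zeta$ give operators related by a unitary $D_v$ that does not depend on $n$.

For an operator $H$ of the form \eqref{eq:dress}, the S-matrix of the time interval $[0,t]$ is $S(t)=e^{it\Hf}e^{-itH}$. On the subspace $\sigma_z=s$, the operator $e^{it\Hf}e^{-itH_\zeta^0}$ equals $W(-\frac s2\int_0^t\zeta_u\,du)$ up to a phase. The Dyson series in $\kappa$ is therefore a sum over paths $\sigma:[0,t]\to\{\pm1\}$ with flips at times $t_1<\dots<t_m$:
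\begin{equation}\label{eq:dyson}
S(t)=\sum_{m=0}^\infty(i\kappa)^m\sum_{\sigma(0)=\pm1}\ \int\limits_{0<t_1<\dots<t_m<t}e^{i\vartheta(\sigma)}\,|\sigma(t)\rangle\langle\sigma(0)|\otimes W(F_\sigma)\,dt_1\dots dt_m\,.
\end{equation}
The real number $\vartheta(\sigma)$ collects the phases \eqref{eq:weyl}. With $\eps_j$ the value of $\sigma$ after the $j$-th flip,
\begin{equation}\label{eq:F}
F_\sigma=-\tfrac12\int_0^t\sigma(u)\zeta_u\,du-\sum_j\eps_jw_{t_j}\,,\qquad
F_\sigma'=-\tfrac12\sigma(0)\zeta+\tfrac12\sigma(t)\zeta_t-\sum_j\eps_j\rho_{t_j}\,.
\end{equation}
The same expansion holds for $t<0$ with the ordering reversed.

\section{The S-matrix of the Spin-Boson model}

Let $S_{n,m}(t)$ be the term of order $m$ in \eqref{eq:dyson} for $H_n$. We first show that the series converges uniformly in the cutoff.

\begin{prop}\label{prop:est}
Let $\alpha<\frac12$, $t\in\R$ and $\Psi=|\pm1\rangle\otimes W(f)\Omega_0$. There is a constant $C$ such that, for all $n$ and $m$,
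\[
\|S_{n,m}(t)\Psi\|^2\le C^m/m!\,.
\]
For each $m$, the vectors $S_{n,m}(t)\Psi$ converge as $n\to\infty$.
\end{prop}

\begin{proof}
Take $t>0$; the other case is the same. The scalar product $\langle S_{n',m}(t)\Psi,S_{n,m}(t)\Psi\rangle$ is an integral over two ordered sets of $m$ flip times, which we list together as $t_1,\dots,t_{2m}$. The two paths $\sigma,\tilde\sigma$ have the same initial and final values. By \eqref{eq:F}, the derivative of $F_\sigma-F_{\tilde\sigma}$ is therefore $-\sum_ie_i\rho^{(n_i)}_{t_i}$, where $n_i\in\{n,n'\}$, and $m$ of the signs $e_i$ are positive and $m$ are negative. By \eqref{eq:weyl} and \eqref{eq:vev}, the modulus of the integrand is
\[
I=\kappa_n^m\kappa_{n'}^m\exp\Big(\tfrac12\sum_{i,j}e_ie_jG_{ij}\Big)\,,\qquad
G_{ij}=\iint\rho^{(n_i)}(x)\rho^{(n_j)}(y)\ln|t_i+x-t_j-y|\,dx\,dy\,.
\]
Since $G_{ii}=-2\alpha\ln n_i+\text{const}$, the diagonal terms cancel the growth of $\kappa_n$ and $\kappa_{n'}$.

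Let $X_i$ be independent random variables with densities $\rho^{(n_i)}/\sqrt{2\alpha}$, and let $p\geq1$ with $2\alpha p<1$. Jensen's inequality and Cauchy's determinant formula give
\[
I^p\le C^m\,\EE\prod_{i<j}|t_i+X_i-t_j-X_j|^{2\alpha p\,e_ie_j}
=C^m\,\EE\Big|\det\Big(\frac1{z_i-z'_j}\Big)_{i,j=1}^m\Big|^{2\alpha p}.
\]
Here $z_i$ and $z_j'$ are the points $t_l+X_l$ with positive and negative sign, respectively. Expand the determinant, and use that $x\mapsto x^{2\alpha p}$ is subadditive and that $|x|^{-2\alpha p}$ is locally integrable. This yields
\begin{equation}\label{eq:Lp}
\int_{[0,t]^{2m}}I^p\le C^m\,m!\,.
\end{equation}
Within each of the two paths, $I$ is symmetric in the times carrying the same sign. So the integral over the two simplices is at most $(\lceil m/2\rceil!\,\lfloor m/2\rfloor!)^{-2}\le4^m(m!)^{-2}$ times the integral over the cube. With $p=1$ and $n=n'$ this proves the bound.

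Now let $n,n'\to\infty$ with the $t_i$ distinct. Then $G_{ij}\to2\alpha\ln|t_i-t_j|$ for $i\neq j$. The phases converge too. They are built from integrals $\int h_1h_2'$, where $h_1,h_2$ are fixed smooth functions or translates of $w^{(n)},w^{(n')}$ to distinct times. Thus the integrand converges almost everywhere, and it is uniformly integrable by \eqref{eq:Lp} with $p>1$. Hence the scalar products have a limit as $n,n'\to\infty$, and $S_{n,m}(t)\Psi$ is a Cauchy sequence.
\end{proof}

\begin{cor}\label{cor:limit}
For $\alpha<\frac12$, the groups $e^{-itH_n}$ converge strongly to a strongly continuous unitary group $e^{-itH}$.
\end{cor}

\begin{proof}
The vectors $\Psi$ above are total, so the limit exists for every $t\in\R$ and is a unitary group. It is weakly measurable on a separable space, hence strongly continuous.
\end{proof}

We call this $H$ the \emph{pointlike model}. It is the strong resolvent limit of the $H_n$.

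From now on $H$ denotes either model, and $\gamma_t(A)=e^{itH}Ae^{-itH}=S(t)^*\tau_t(A)S(t)$. We say that $H$ is in \emph{standard position} if $\supp\zeta\subset[0,R]$ for some $R$. This can always be arranged, by a translation for the smeared model and by a change of frame for the pointlike one.

In standard position $S(t)$ commutes with $\cA(-\infty,0)$ for $t\geq0$. This follows from \eqref{eq:dyson} and \eqref{eq:F}, and for the pointlike model by letting $n\to\infty$. So $S(t)\in M$ by \eqref{eq:dual}, and
\begin{equation}\label{eq:half}
\gamma_t(M)\subset M\,,\qquad\gamma_{-t}(M)=\tau_{-t}(M)\,,\qquad t\geq0\,.
\end{equation}
The algebra $M$ describes the atom together with the part of the field that it can still meet. The next estimate is the central one.

\begin{prop}\label{prop:dom}
Let $H$ be in standard position. There is a normal positive functional $\bar\omega$ on $M$ such that, for every unit vector $\psi\in\cH$ and every positive $A\in M$,
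\[
\limsup_{t\to+\infty}\,\langle\psi,\gamma_t(A)\psi\rangle\le\bar\omega(A)\,.
\]
\end{prop}

\begin{proof}
Write $A=(A_{ss'})$ as a matrix with entries in $\cA(0,\infty)$.

Consider the smeared model. By \eqref{eq:dyson},
\[
S(R)=\int d\lambda(\sigma)\,c(\sigma)\,|\sigma(R)\rangle\langle\sigma(0)|\otimes W(F_\sigma)\,,
\]
where $|c(\sigma)|=1$ and $\lambda$ is a positive measure of mass $2e^{\kappa R}$. The Cauchy--Schwarz inequality gives
\[
S(R)^*\tau_R(A)S(R)\le y:=2e^{\kappa R}\int d\lambda(\sigma)\,W(F_\sigma)^*\,\tau_R(A_{++}+A_{--})\,W(F_\sigma)\,.
\]
Conjugation by Weyl operators preserves localization, so $y\in\cA(R,\infty)$. For $t\geq R$ we have $S(t)=\tau_{t-R}(S(R))\,S(t-R)$. The factor $S(t-R)$ involves only test functions supported in $[0,t]$, so it commutes with $\tau_{t-R}(y)\in\cA(t,\infty)$. Therefore $\gamma_t(A)\le\tau_{t-R}(y)$.

For the pointlike model, let $H'$ be the model in the frame $\zeta_{-R}$, which is supported in $[-R,0]$. Then $H=D_v^*H'D_v$ with $\supp v\subset[-R,R]$. By \eqref{eq:F} and the limit $n\to\infty$, the S-matrix $S'(t)$ of $H'$ commutes with $\cA(t,\infty)$. A positive $2\times2$ operator matrix is at most twice its diagonal part, so
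\[
D_vAD_v^*\le y:=2\sum_{s=\pm1}W(sv/2)\,A_{ss}\,W(sv/2)^*\in\cA(0,\infty)\,.
\]
Hence $\gamma_t(A)\le D_v^*S'(t)^*\tau_t(y)S'(t)D_v=\tau_t(y)$ for $t\geq R$.

In both cases $\bar\omega(A):=\omega_0(y)$ is normal and positive, and the claim follows from \eqref{eq:mix}.
\end{proof}

By a \emph{mean} of a unit vector $\psi$ we understand a weak-$*$ limit point, as $T\to\infty$, of the states $\frac1T\int_0^T\langle\psi,\gamma_t(\cdot)\psi\rangle dt$ on $B(\cH)$. Means are $\gamma$-invariant. By Proposition~\ref{prop:dom}, all means and all weak-$*$ limits of means are dominated by $\bar\omega$ on $M$. They are therefore \emph{normal on $M$}, and by invariance and \eqref{eq:half} also on every $\tau_{-t}(M)$.

\section{Interacting fields}

Let $E=\inf\spec H$, and let $P_\eta$ be the spectral projection of $H$ for $[E,E+\eta]$. We need the form bound
\begin{equation}\label{eq:form}
\Hf\le C(H-E+1)\,.
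\end{equation}
It is standard for the smeared model. In the appendix we prove it for the $H_n$, uniformly in $n$, and for the pointlike model.

To treat all cases at once, let $\varrho$ be the coupling profile. It is $\rho$ for the smeared model, $\rho^{(n)}$ for $H_n$, and $\sqrt{2\alpha}$ times the Dirac measure at $0$ for the pointlike model. Let $w$ be the compactly supported primitive of $\varrho-\zeta$. For Schwartz $f$ put
\[
\tilde J(f)=J(f)+\pi\sigma_z{\textstyle\int}wf'\,,\qquad h_f(s)=\int\varrho(x)f'(x+s)\,dx\,,\qquad\sigma_z(s)=\gamma_s(\sigma_z)\,.
\]
Note that $\hat h_f(\nu)=-i\nu\,\hat\varrho(-\nu)\hat f(\nu)$. The equation of motion is
\begin{equation}\label{eq:eom}
\gamma_t\big(\tilde J(f_{-t})\big)=\tilde J(f)-\pi\int_0^th_f(s)\,\sigma_z(s)\,ds\,.
\end{equation}
For the smeared model this follows by differentiation. For $H_n$ it follows from $D_w^*J(f)D_w=\tilde J(f)$. For the pointlike model and real $f$, both sides of the identity for $H_n$ converge in the strong resolvent sense, because the last term is uniformly bounded and converges strongly. By linearity and \eqref{eq:form}, the identity holds for complex $f$ on the form domain of $H$.

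It follows that $\gamma_t(J(f_{-t}))$ differs by a bounded operator, whose norm tends to zero as $t\to\pm\infty$, from the asymptotic field
\begin{equation}\label{eq:as}
J_\pm(f)=\tilde J(f)-\pi\int_0^{\pm\infty}h_f(s)\,\sigma_z(s)\,ds\,.
\end{equation}
We have $\gamma_t(J_\pm(f))=J_\pm(f_t)$. For real $f$ the unitaries $W_\pm(f)=e^{iJ_\pm(f)}$ are the norm limits of $\gamma_t(W(f_{-t}))$, so they satisfy \eqref{eq:weyl}. In standard position, \eqref{eq:as} shows that
\begin{equation}\label{eq:past}
W_+(f)=W(f)\qquad\text{for real }f\in C_c^\infty(-\infty,0)\,.
\end{equation}

We call $f$ \emph{lowering} if $\hat f\in C_c^\infty(-\infty,0)$. Then $J(f)$ is an annihilation operator, and by covariance $J_\pm(f)$ lowers the energy by at least the distance of $\supp\hat f$ from $0$.

The next lemma expresses that a system of finite energy cannot radiate forever.

\begin{lem}\label{lem:dark}
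Let $H$ be in standard position with $\hat\varrho(k)\neq0$ for all $k>0$. Let $\omega$ be a mean of a unit vector $\psi\in P_\Lambda\cH$, $\Lambda<\infty$. Then there is a probability measure $\mu$ supported in $[0,\infty)$ with
\[
\omega\big(\sigma_z(s)\sigma_z(t)\big)=\int e^{i(t-s)\nu}d\mu(\nu)\,.
\]
\end{lem}

\begin{proof}
The state $\omega$ is invariant and normal on every $\tau_{-t}(M)$. So the left side is a continuous positive definite function of $t-s$, and Bochner's theorem gives a measure $\mu$ on $\R$. For $h\in L^1(\R)$ and $\sigma_z[h]=\int h(s)\sigma_z(s)ds$ we get $\omega(\sigma_z[h]^*\sigma_z[h])=\int|\hat h|^2d\mu$, first for compactly supported $h$ and then by norm approximation.

Let $f$ be lowering. By Plancherel's theorem,
\[
\int\|J(f_t)\chi\|^2dt\le2\pi\|\hat f\|_\infty^2\,\langle\chi,\Hf\chi\rangle\,.
\]
Apply this to $\chi=e^{-iTH}\psi$ and let $T\to\pm\infty$. Fatou's lemma and \eqref{eq:form} show that $\int\|J_\pm(f_t)\psi\|^2dt<\infty$. By \eqref{eq:as} we have $\pi\sigma_z[h_f]=J_-(f)-J_+(f)$, so $t\mapsto\|\gamma_t(\sigma_z[h_f])\psi\|^2$ is integrable. Its time average vanishes, which means $\int|\hat h_f|^2d\mu=0$. Since $\hat\varrho$ has no zeros on $(0,\infty)$, varying $f$ gives $\mu((-\infty,0))=0$.
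\end{proof}

\section{The ground state}

The infrared input is a bound on the response to a bias:
\begin{equation}\label{eq:bias}
H-\eps\sigma_z\geq E-C|\eps|^{1+\delta}\qquad\text{for all }\eps\in\R\,,
\end{equation}
with some $\delta>0$. In the appendix we prove it for every smeared model with $\alpha<1$, and for the $H_n$ with constants independent of $n$. For the pointlike model it is part of Proposition~\ref{prop:gs} below.

Compressing \eqref{eq:bias} with $P_\eta$ gives $\|P_\eta\sigma_zP_\eta\|\le\eta/\eps+C\eps^\delta$ for all $\eps>0$. So there is $\delta'\in(0,1)$ with
\begin{equation}\label{eq:soft}
\|P_\eta\sigma_zP_\eta\|\le C\eta^{\delta'}\,.
\end{equation}

Choose an orthonormal basis $(u_j)$ of $\mathfrak h$ such that each $u_j$ lies in $C_c^\infty(0,1)$ or in $C_c^\infty(1,\infty)$, and such that their span is dense for the norm $\|(1+k^{-1/2})u\|$. Put $N_l=\sum_{j\le l}a^*(u_j)a(u_j)$.

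\begin{lem}\label{lem:number}
If \eqref{eq:bias} holds, then $\limsup_{\eta\to0}\|P_\eta N_lP_\eta\|\le C$ with $C$ independent of $l$. For the $H_n$ the constant is also independent of $n$.
\end{lem}

\begin{proof}
The modes supported in $(1,\infty)$ contribute at most $\Hf$, which is controlled by \eqref{eq:form}.

Let $f$ be lowering and let $\psi\in P_\eta\cH$ be a unit vector. For small $\eta$ we have $J_-(f)\psi=0$. Insert this into \eqref{eq:as}, and use $\|\sigma_z(s)\psi-e^{is(H-E)}\sigma_z\psi\|\le|s|\eta$. Carrying out the integral over $s<0$ gives the pull-through formula
\[
J(f)\psi=\int_0^\infty\sqrt k\,\hat f(-k)\,\xi(k)\,dk+O(\eta)\,,\qquad
\xi(k)=\frac1{2\sqrt k}\Big(\hat\varrho(k)-\hat\zeta(k)-\frac{k\,\hat\varrho(k)}{H-E+k}\Big)\sigma_z\psi\,.
\]
The error is uniform in $\psi$. We have $|\hat\varrho|\le C$ and $|\hat\varrho(k)-\hat\zeta(k)|\le Ck$. For $\eta^2\le k\le1$, \eqref{eq:soft} gives
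\[
\|k(H-E+k)^{-1}\sigma_z\psi\|\le\|P_{\sqrt k}\,\sigma_z\psi\|+\sqrt k\le Ck^{\delta'/2}\,.
\]
Thus $\int_{\eta^2}^1\|\xi(k)\|^2dk\le C$. Each $a(u_j)$ equals $J(f)$ for a lowering $f$, so Bessel's inequality bounds the contribution of the finitely many modes supported in $(0,1)$.
\end{proof}

\begin{prop}\label{prop:low}
Let $H$ be in standard position and assume \eqref{eq:bias}. Let $\omega$ be a state on $B(\cH)$ that is normal on $M$ and satisfies $\omega(P_\eta)=1$ for all $\eta>0$. Then $\omega$ agrees on $M$ with a density matrix whose range lies in $\ker(H-E)$. Such states $\omega$ exist, so $E$ is an eigenvalue.
\end{prop}

\begin{proof}
For existence, take means of unit vectors in $P_{1/j}\cH$ and a weak-$*$ limit point as $j\to\infty$.

We have $\omega(A)=\omega(P_\eta AP_\eta)$ for all $\eta$. So $\omega$ is $\gamma$-invariant, and hence normal on every $\tau_{-t}(M)$.

By Lemma~\ref{lem:number}, $\omega(\min(N_l,K))\le C$ for all $l$ and $K$. A state with uniformly bounded particle number is normal in the Fock representation \cite[Thm.~5.2.14]{BrR}. So there is a density matrix $\mathsf d$ on $\cH$ that agrees with $\omega$ on products of spin matrices and Weyl operators of vectors in the span of the $u_j$.

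By \eqref{eq:form}, the product of a Weyl operator with $P_1$ depends norm continuously on the one-particle vector, for the norm $\|(1+k^{-1/2})u\|$. The agreement therefore extends to all $W(f)$ with $f\in C_c^\infty(\R)$. By normality it extends to the $\gamma$-invariant, weakly dense algebra $\mathfrak A=\bigcup_{t\ge0}\tau_{-t}(M)$, and then to its norm closure.

Let $A\in\mathfrak A$ and let $h$ be lowering. Then $A[h]=\int h(t)\gamma_t(A)dt$ lies in the norm closure of $\mathfrak A$, and $A[h]P_\eta=0$ for small $\eta$. Hence $A[h]\,\mathsf d^{1/2}=0$. By Kaplansky's density theorem this holds for all $A\in B(\cH)$.

Now let $\xi$ be in the range of $\mathsf d$. Put $\xi'=(P_\Lambda-P_{3\eta})\xi$ and take $0\ne\chi\in P_\eta\cH$. The operator $A=|\chi\rangle\langle\xi'|$ satisfies $A[h]=A$ for a suitable lowering $h$. So $\langle\xi',\xi\rangle=0$, that is $\xi'=0$. Since $\eta$ and $\Lambda$ are arbitrary, $\xi\in\ker(H-E)$.
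\end{proof}

\begin{lem}\label{lem:irr}
Assume \eqref{eq:bias}. Let $Y$ be a bounded operator commuting with $\sigma_z$ and all $e^{itH}$. Suppose that $Y$ commutes either with all $W_+(f)$, or with all $W(f)$ with $f$ even. Then $Y$ is a scalar.
\end{lem}

\begin{proof}
The operator $Y$ commutes with all $\sigma_z(s)$. In the first case it commutes with all $W(f)$, by \eqref{eq:as}. In the second case it commutes with the Weyl operators of all translates of even functions, by \eqref{eq:eom}, and these functions span a dense real subspace of $\mathfrak h$. So in both cases $Y$ is a spin matrix, and it is diagonal. If it were not a scalar, $\sigma_z$ would commute with $H$. Then $\inf\spec(H-\eps\sigma_z)=E-|\eps|$ for all $\eps$ of one sign, contradicting \eqref{eq:bias}.
\end{proof}

\begin{prop}\label{prop:gs}
For the smeared model with $\alpha<1$ and for the pointlike model, \eqref{eq:bias} holds and $E$ is a simple eigenvalue.
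\end{prop}

\begin{proof}
For the smeared model, $E$ is an eigenvalue by Proposition~\ref{prop:low}. It is simple because $e^{-tH}$ is positivity improving in a Schr\"odinger representation of $\cF$ in which $\sigma_z$ and $J(\rho)$ are diagonal \cite{HHS2}.

For the pointlike model, use the even frame $\zeta=\rho$ and the Schr\"odinger representation in which $J(f)$ is diagonal for even $f$. The $w^{(n)}$ are odd, so $D_{w^{(n)}}^{\pm1}$ act by translations and preserve positivity. Thus each $H_n$ has a normalized ground state $\Omega_n\geq0$. Its energy $E_n$ lies in $[-C,0]$, by the appendix, and $\langle\Omega_n,N\Omega_n\rangle\le C$ by Lemma~\ref{lem:number}.

For a unit vector $\phi\geq0$ in Gaussian space, the logarithmic Sobolev inequality \cite{Gross} states that $\int\phi^2\ln\phi\le\langle\phi,N\phi\rangle$. By Jensen's inequality this implies $\int\phi\geq e^{-\langle\phi,N\phi\rangle}$. Applying it to the larger spin component of $\Omega_n$, we see that the overlap of $\Omega_n$ with $(|1\rangle+|{-1}\rangle)\otimes\Omega_0$ is bounded away from zero.

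Along a subsequence, $E_n\to E_\infty$ and $\Omega_n$ converges weakly to a nonzero vector. By Corollary~\ref{cor:limit} this vector is an eigenvector of $H$ with eigenvalue $E_\infty$. The inequalities $H_n-\eps\sigma_z\geq E_n-C|\eps|^{1+\delta}$ pass to the strong resolvent limit. They give $E=E_\infty$ and \eqref{eq:bias}.

The limit semigroup $e^{-tH}$ preserves positivity. If $\xi\geq0$ is a ground state, then multiplication by the indicator function of $\{\xi>0\}$ commutes with $e^{-tH}$. It is a scalar by Lemma~\ref{lem:irr}. So every nonnegative ground state is strictly positive, and $E$ is simple by the Perron--Frobenius argument.
\end{proof}

\section{Asymptotic completeness}

Let $\Omega$ be the normalized ground state. By \eqref{eq:mix},
\[
\langle\Omega,W_\pm(f)\Omega\rangle=\lim_{t\to\pm\infty}\langle\Omega,W(f_{-t})\Omega\rangle=\omega_0(W(f))\,.
\]
Hence the wave operators
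\[
\cW_\pm:\cF\to\cH\,,\qquad\cW_\pm W(f)\Omega_0=W_\pm(f)\Omega\qquad(f\in C_c^\infty(\R)\text{ real})
\]
are isometries, and $e^{it(H-E)}\cW_\pm=\cW_\pm e^{it\Hf}$. Asymptotic completeness is the statement that they are onto.

\begin{thm}\label{thm:main}
Let $\kappa>0$ be arbitrary, and let $H$ be one of the following:
\begin{enumerate}
\item[(a)] the smeared model with $\alpha<1$ and $\hat\rho(k)\neq0$ for all $k>0$;
\item[(b)] the pointlike model with $0<\alpha<\frac12$.
\end{enumerate}
Then $H$ has a unique ground state, and the wave operators $\cW_\pm$ are unitary.
\end{thm}

\begin{proof}
The first statement is Proposition~\ref{prop:gs}. Complex conjugation in $\cH$ reverses time and replaces $\rho,\zeta$ by their reflections, so it suffices to treat $\cW_+$. Translations and changes of frame do not affect the statement, so we may assume standard position.

Let $X$ be the projection onto the range of $\cW_+$. It commutes with $H$ and with all $W_+(f)$. By \eqref{eq:past} and \eqref{eq:dual} we have $X\in M$. By the cyclicity of $\Omega_0$,
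\begin{equation}\label{eq:RS}
X\cH=\overline{\cA(-\infty,0)\Omega}\,.
\end{equation}
Suppose that $X^\perp=1-X\neq0$.

\emph{Step 1. The infimum $E'$ of the spectrum of $H$ on $X^\perp\cH$ is larger than $E$.}
Otherwise there are unit vectors in $X^\perp P_{1/j}\cH$ for all $j$. Take their means and a weak-$*$ limit point $\omega$ as $j\to\infty$. Then $\omega$ is normal on $M$, $\omega(P_\eta)=1$ for all $\eta$, and $\omega(X)=0$. By Propositions~\ref{prop:low} and~\ref{prop:gs}, $\omega$ coincides on $M$ with the ground state. Since $X\in M$, this gives $\omega(X)=1$, a contradiction.

\emph{Step 2. We have $X^\perp\sigma_z\Omega=0$.}
Otherwise choose $\Lambda$ such that $P_\Lambda X^\perp\sigma_z\Omega\neq0$, and let $\psi$ be this vector, normalized. Let $\omega$ be a mean of $\psi$. It is normal on $M$, so $\omega|_M=\sum_j\langle\psi_j,\cdot\,\psi_j\rangle$ for some vectors $\psi_j\in\cH$. Since $\omega(X)=0$, all $\psi_j$ lie in $X^\perp\cH$. The support $Q\in M$ of $\omega|_M$ is the projection onto the closed span of the vectors $B\psi_j$ with $B\in M'$. It satisfies $Q\le X^\perp$.

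Fix $j$ and $B\in M'$, and consider
\[
G(t)=\langle\sigma_z(t)\Omega,B\psi_j\rangle=\langle\sigma_z\Omega,e^{-it(H-E)}B\psi_j\rangle\,,\qquad t\in\R\,.
\]
The vector $B\psi_j$ lies in $X^\perp\cH$. Hence $G(t)=\int e^{it\nu}dm_1(\nu)$ for a finite complex measure $m_1$ supported in $(-\infty,E-E']$.

For $t\geq0$ we have $\sigma_z(t)\in M$ by \eqref{eq:half}, so also
\[
G(t)=\langle B^*\Omega,\sigma_z(t)\psi_j\rangle\,.
\]
By Lemma~\ref{lem:dark}, the vectors $(\sigma_z(t)\psi_i)_i\in\cH\otimes\ell^2$, $t\geq0$, have the same Gram matrix as the functions $e^{it\nu}$ in $L^2(\mu)$. Therefore $G(t)=\int e^{it\nu}dm_2(\nu)$ for $t\geq0$, with a finite complex measure $m_2$ supported in $[0,\infty)$.

The Fourier transform of $m_1-m_2$ vanishes on a half-line. By the theorem of F.\ and M.\ Riesz, $m_1-m_2$ has a density in a Hardy space $H^1$. This density vanishes on the interval $(E-E',0)$, which is nonempty by Step 1, so it vanishes identically. As the supports of $m_1$ and $m_2$ are disjoint, $m_1=0$.

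Thus $G(t)=0$ for all $t\in\R$, all $j$ and all $B$. This means $Qe^{itH}\sigma_z\Omega=0$ for all $t$. Since $Q=QX^\perp$, it follows that $Qg(H)X^\perp\sigma_z\Omega=0$ for every bounded Borel function $g$. In particular $Qe^{-itH}\psi=0$ for all $t$. Hence $\omega(Q)=0$, whereas $\omega(Q)=1$ by the definition of the support. This contradiction proves Step 2.

\emph{Step 3.}
For $B\in\cA(-\infty,0)$, Step 2 gives $\sigma_zB\Omega=B\sigma_z\Omega\in X\cH$. By \eqref{eq:RS}, $\sigma_z$ leaves $X\cH$ invariant, so it commutes with $X$. By Lemma~\ref{lem:irr}, $X$ is a scalar. Since $X\Omega=\Omega$, we get $X=1$, contrary to our assumption.
\end{proof}

\begin{cor}
Under the assumptions of Theorem~\ref{thm:main}, the scattering operator $\cW_+^*\cW_-$ is unitary, and $H-E$ is unitarily equivalent to $\Hf$. In particular $H$ has no excited eigenvalues and no singular continuous spectrum. Every state relaxes to the ground state: for all unit vectors $\psi\in\cH$, all $r\geq0$ and all $A\in M_2(\C)\otimes\cA(-r,\infty)$,
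\[
\lim_{t\to+\infty}\langle\psi,e^{itH}Ae^{-itH}\psi\rangle=\langle\Omega,A\Omega\rangle\,.
\]
\end{cor}

\begin{proof}
Only the last statement needs proof, and we may assume standard position. By \eqref{eq:RS} it suffices to take $\psi=B\Omega$ with $B\in\cA(-\infty,0)$. For $t\geq r$ we have $\gamma_t(A)\in M$, so the expectation value equals $\langle B^*B\Omega,e^{it(H-E)}A\Omega\rangle$. The claim follows from the Riemann--Lebesgue lemma.
\end{proof}

\section{Conclusion and outlook}

We have constructed the Ohmic spin-boson model without cutoff for $\alpha<1/2$, and proved asymptotic completeness for it and for localized couplings with $\alpha<1$. The main input is that the S-matrix is a convergent superposition of vertex operators, which shift the field without changing its localization. No rate of relaxation is needed, and none is obtained.

Some restriction on $\alpha$ is necessary, since the Ohmic model has no ground state at large coupling \cite{BHKP}. The value $\alpha=1$ is where the localization transition is expected for small tunnelling \cite{Leg}. Our other hypotheses come from the method. Compact support of $\rho$ is used for \eqref{eq:half} and Proposition~\ref{prop:dom}, so at weak coupling the results of \cite{FS,DGK} cover form factors that ours do not. The absence of zeros of $\hat\rho$ is used only in Lemma~\ref{lem:dark}. The pointlike model with $1/2\le\alpha<1$ requires an additional energy renormalization and is not treated here.

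It would be interesting to describe scattering in the localized phase, where charged sectors of the field should appear, and to apply Proposition~\ref{prop:dom} at positive temperature.

\appendix
\section{Calculations}

Both estimates use the Feynman--Kac formula for the smeared model \cite{Sp89,HHS2}. Put
\[
b(u)=\tfrac12\int_0^\infty k|\hat\rho(k)|^2e^{-k|u|}dk\,.
\]
Then $\inf\spec(H[\rho,\kappa]-\eps\sigma_z)=-\lim_{T\to\infty}T^{-1}\ln Z_T(\eps)$, where
\begin{equation}\label{eq:FK}
Z_T(\eps)=e^{-\frac{\pi T}4\int\rho^2}\sum_{m,\,\sigma(0)}\kappa^m\!\!\!\int\limits_{0<t_1<\dots<t_m<T}\!\!\!\exp\Big(\eps\int_0^T\!\sigma+\tfrac14\iint_{[0,T]^2}b(t-s)\sigma(t)\sigma(s)\Big)\,dt_1\dots dt_m\,.
\end{equation}

\medskip\noindent\textbf{Proof of \eqref{eq:form}}

\medskip
We first show that $E_n\geq-C$. Use \eqref{eq:FK} with $\rho^{(n)}$, $\kappa_n$ and $\eps=0$. Since $\int_\R b=\pi\int(\rho^{(n)})^2$, the weight of a path, including the prefactor but not $\kappa_n^m$, is at most
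\[
\exp\Big(-\tfrac18\iint_{[0,T]^2}b(t-s)\,(\sigma(t)-\sigma(s))^2\Big)\,.
\]
Dropping the modes $k<1$ from $b$ increases this. For the remaining modes, extend $\sigma$ by constants to all of $\R$. This costs a factor $C_n$ independent of $T$. We have
\[
\tfrac1{16}\iint_{\R^2}e^{-k|t-s|}(\sigma(t)-\sigma(s))^2=\frac1{2k^2}\sum_{i,j}(-1)^{i-j}e^{-k|t_i-t_j|}\,.
\]
With the decreasing function $K_n(t)=\int_1^\infty|\hat\rho(k/n)|^2e^{-kt}dk/k$, the weight is therefore at most
\[
C_n\,e^{-mK_n(0)/2}\exp\Big(-\sum_{i<j}(-1)^{j-i}K_n(t_j-t_i)\Big)\le C_n\,e^{-mK_n(0)/2}\prod_{i<m}e^{K_n(t_{i+1}-t_i)}\,,
\]
where we estimated each alternating sum over $j$ by its first term.

Now $\kappa_ne^{-K_n(0)/2}\le C$, and $e^{K_n(t)}\le C(1+t^{-2\alpha})$ because $|\hat\rho|^2\le2\alpha$. Since $2\alpha<1$, we can choose $a$, independent of $n$, so that $\int_0^\infty(1+t^{-2\alpha})e^{-at}dt$ is as small as we like. Summing over $m$ gives $Z_T(0)\le C_n'(1+T)e^{aT}$, so $E_n\geq-a$.

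Apply this with $2\kappa$ in place of $\kappa$. In the frame $\zeta$,
\[
H_n(\kappa)=\tfrac12H^0_\zeta+\tfrac12H_n(2\kappa)\geq\tfrac14\Hf-C\,.
\]
Trial states with fixed spin show that $E_n\le0$, so \eqref{eq:form} holds for the $H_n$ uniformly. The resulting inequality $(H_n+C')^{-1}\le C(\Hf+1)^{-1}$ passes to the strong limit. This gives \eqref{eq:form} for the pointlike model.

\medskip\noindent\textbf{Proof of \eqref{eq:bias} for the smeared model and for the $H_n$}

\medskip
There are constants $\beta<1$, $K$ and $c$ such that, for all $u>0$, $0<d<\ell$ and $\ell'\geq1$,
\begin{equation}\label{eq:hyp}
u^2b(u)\le K\,,\qquad\int_d^\ell u\,b(u)\,du\le K+\beta\ln\frac\ell d\,,\qquad\kappa\,e^{-\int_0^{\ell'}u\,b(u)du}\geq c\,\ell'^{-\beta}\,.
\end{equation}
For a smeared model with $\alpha<1$ this holds because $b$ is bounded and $u^2b(u)\to\alpha$ as $u\to\infty$. For $(\rho^{(n)},\kappa_n)$ it holds uniformly in $n$ with $\beta=\alpha$, because $b(u)\le\min(Cn^2,\alpha u^{-2})$ and $\kappa_n=\kappa n^\alpha$. We show that \eqref{eq:hyp} implies \eqref{eq:bias}. By symmetry we may take $\eps>0$, and only $\eps\le1$ needs proof.

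\emph{Reduction to percolation.} Consider three independent Poisson processes on $\R$: marks with intensity $\kappa$, bonds $\{s<t\}$ with intensity $b(t-s)$, and links to a ghost vertex with intensity $2\eps$. Points are connected by bonds and by intervals containing no mark.

Up to normalization, the weight in \eqref{eq:FK} arises by summing, in $[0,T]$, over all spin assignments that are constant on clusters and equal to $+1$ on the cluster of the ghost \cite{AKN}. So the expectation of $\sigma(t)$ is the probability that $t$ is connected to the ghost, in the Poisson measure reweighted by $2^\#$. Here $\#$ is the number of clusters other than that of the ghost.

The number $\#$ decreases when bonds or links are added or marks are removed. By the Harris--FKG inequality \cite[Thm.~20.4]{LP}, the reweighting lowers the connection probability. Let $\mathcal C$ be the cluster of $0$ in the independent model on $\R$ without ghost. Then for every $\ell$
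\[
T^{-1}\partial_\eps\ln Z_T(\eps)\le\PP\big(\mathcal C\not\subset[-\ell,\ell]\big)+4\eps\ell\,.
\]
It therefore suffices to prove
\begin{equation}\label{eq:perc}
\PP\big(\mathcal C\not\subset[-\ell,\ell]\big)\le C\ell^{-c}\,.
\end{equation}
Indeed, taking $\ell=\eps^{-1/2}$ and integrating in $\eps$ then gives \eqref{eq:bias}.

\emph{Cuts at one scale.} Let $r\geq2$. Let $V$ be the number of marks in $[r,2r]$ that are not covered by any bond of length at most $r/2$. With $q=\exp(-\int_0^{r/2}ub(u)du)$ we have $\EE V=\kappa rq\geq c$.

Two points at distance $d<r/2$ are both uncovered with probability
\[
q^2\exp\int_d^{r/2}(u-d)\,b(u)\,du\le e^Kq^2(r/d)^\beta\,,
\]
and for larger $d$ the probability is $q^2$. Since $\beta<1$, it follows that $\EE V^2\le\EE V+C(\EE V)^2$. Hence $\PP(V>0)\geq c$, uniformly in $r$. The same holds for $[-2r,-r]$.

\emph{Many scales.} Let $r_j=L^j$ for $1\le j\le j_0$, with $L\geq10$ to be chosen. Say that a bond $\{x,y\}$ with $|x|\le|y|$ \emph{spoils} $j$ if
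\[
|x-y|>r_j/2\,,\qquad|x|\le2r_j\,,\qquad|y|\geq r_j\,.
\]
Suppose that no bond spoils $j$, and that both intervals $\pm[r_j,2r_j]$ contain an uncovered mark in the sense above. Then $\mathcal C$ lies between these two marks.

The scales spoiled by a given bond are consecutive. By \eqref{eq:hyp}, the bonds that spoil both $j$ and $j+m-1$ have total intensity at most $16KL^{1-m}$. The short bonds that enter the definition of uncovered marks belong to disjoint sets for different scales and sides, and they spoil no scale.

Let $A_j$ be the event that the two uncovered marks exist at scale $j$ and that no bond spoils $j$ alone. These events are independent of each other and of the bonds that spoil at least two scales. Moreover $\PP(A_j)\geq c_0$, with $c_0\in(0,1)$ independent of $L$.

Let $Y$ be the total number of scales spoiled by the bonds that spoil at least two, counted with multiplicity. Conditioning on these bonds, and using the exponential formula for Poisson processes, we get
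\[
\PP\big(\mathcal C\not\subset[-2r_{j_0},2r_{j_0}]\big)\le\EE(1-c_0)^{j_0-Y}\le(1-c_0)^{j_0}\exp\Big(16Kj_0\sum_{m\geq2}L^{1-m}(1-c_0)^{-m}\Big)\,.
\]
For large $L$ the right side is at most $(1-c_0)^{j_0/2}$. This proves \eqref{eq:perc}, with constants depending only on those in \eqref{eq:hyp}.

\end{document}
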